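# On the block complexity of algebraic numbers: the order $n\log n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(n)$ be the number of distinct blocks of length $n$ in the $b$-ary expansion of an irrational algebraic number of degree $d$. We prove that $\limsup p(n)/(n\log n)>0$. More precisely, the integers $n$ with $p(n)\le\delta n\log n$ form a set of upper logarithmic density at most $10^6\delta\log(4d)$. The proof uses a version of Roth's Lemma in which the required ratio of consecutive degrees is independent of the number of variables.

## 1. Introduction

Fix an integer $b\ge2$ and an irrational number $\xi$ in $(0,1)$, and write
$$\xi=\sum_{j\ge1}a_jb^{-j},\qquad a_j\in\{0,1,\dots,b-1\}.$$
The block complexity of this expansion is
$$p(n,\xi,b)=\operatorname{Card}\{a_{k+1}\dots a_{k+n}:k\ge0\}.$$
For algebraic $\xi$ one expects that $p(n,\xi,b)=b^n$, but the known lower bounds are only slightly more than linear. Bugeaud and Evertse [3, Theorem 2.1] proved that
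$$\limsup_{n\to+\infty}\frac{p(n,\xi,b)}{n(\log n)^\eta}=+\infty\tag{1.1}$$
for every $\eta<1/11$. Stephan [19] recently extended this to every $\eta<1/2$.

We show that, if $\xi$ is algebraic of degree $d$, then
$$\limsup_{n\to+\infty}\frac{p(n,\xi,b)}{n\log n}\ \ge\ \frac{10^{-6}}{\log(4d)}.\tag{1.2}$$
Moreover, a lower bound of order $n\log n$ holds for most $n$, in the sense of logarithmic density. All our estimates are explicit and independent of $b$.

The proofs of (1.1) apply a quantitative Subspace Theorem to approximations that come from repeated blocks. We run Roth's method directly on these approximations, and make two savings. Suppose that the length of each repeated block is at least $1/K$ times its position. First, a suitable choice of monomials lets us use an auxiliary polynomial in $O(K)$ blocks of variables, where the usual construction needs about $K^2$. Second, our form of Roth's Lemma only asks that the lengths of the repeated blocks grow geometrically with an absolute ratio, starting from a bound exponential in $K$.

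The results are stated in Section 2. Section 3 contains the statement of Roth's Lemma, whose proof is given in an appendix. In Section 4 we pass from repetitions to integer points, and in Section 5 we construct the auxiliary polynomial. The proofs are completed in Section 6, and Section 7 says what remains open.

## 2. Block complexity and repetitions in $b$-ary expansions

From now on, $\xi$ is algebraic of degree $d\ge2$. We denote by $H$ the largest absolute value of the coefficients of its minimal polynomial over $\mathbf Z$.

Ferenczi and Mauduit [10] deduced from Ridout's theorem that $p(n,\xi,b)-n$ tends to infinity. Using the transcendence criterion of [2], which rests on the Subspace Theorem, Adamczewski and Bugeaud [1] obtained
$$\lim_{n\to+\infty}p(n,\xi,b)/n=+\infty.\tag{2.1}$$
The quantitative Subspace Theorem then led to (1.1) for $\eta<1/11$ in [3]. Building on the work of Evertse and Ferretti [8], Stephan reached $\eta<1/4$ in [18] and $\eta<1/2$ in [19]. He also explains in [19] why that approach stops at $1/2$.

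The upper logarithmic density of a set $\mathcal N$ of positive integers is
$$\limsup_{N\to+\infty}\frac1{\log N}\sum_{n\in\mathcal N,\ n\le N}\frac1n.$$

**Theorem 2.1.** *Let $b\ge2$ be an integer and $\xi\in(0,1)$ an algebraic number of degree $d\ge2$. For every $\delta>0$, the set of integers $n$ with*
$$p(n,\xi,b)\le\delta\,n\log n$$
*has upper logarithmic density at most $10^6\delta\log(4d)$. In particular, (1.2) holds.*

Thus, if $\psi(n)$ tends to infinity, however slowly, then $p(n,\xi,b)\ge n\log n/\psi(n)$ outside a set of logarithmic density zero. This gives (1.1) for every $\eta<1$, and the upper limit becomes a limit along a set of logarithmic density one.

Only the first repetition of a block of length $n$ is used in the proof. Let $R(n,\xi,b)$ be the least $t\ge1$ such that
$$a_{t+1}\dots a_{t+n}=a_{s+1}\dots a_{s+n}\quad\text{for some } s \text{ with } 0\le s<t.\tag{2.2}$$
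The function $R(n,\xi,b)+n$ was studied by Bugeaud and Kim [4]. By the box principle,
$$R(n,\xi,b)\le p(n,\xi,b).\tag{2.3}$$
We derive Theorem 2.1 from the following inequality.

**Theorem 2.2.** *Let $b$ and $\xi$ be as in Theorem 2.1. For every real $K\ge1$,*
$$\sum_{n\,:\,R(n,\xi,b)\le Kn}\frac1n\ \le\ 10^6K\log(4d)+\log\log(3H).\tag{2.4}$$

Theorem 2.2 also contains (2.1). Indeed, $R$ is non-decreasing in $n$, so $R(n,\xi,b)\le Kn$ implies $R(n',\xi,b)\le2Kn'$ for $n/2\le n'\le n$. By (2.4), this can happen for only finitely many $n$.

## 3. A version of Roth's Lemma

The length $L(F)$ of a polynomial $F$ is the sum of the absolute values of its coefficients. For a fraction $p/q$ in lowest terms we put $h(p/q)=\log\max(|p|,|q|)$.

Let $r_1,\dots,r_m$ be positive integers. For $\mathbf i\in\mathbf Z_{\ge0}^m$ we write
$$(\mathbf i/\mathbf r)=\sum_{j=1}^m\frac{i_j}{r_j},\qquad \partial_{\mathbf i}=\prod_{j=1}^m\frac1{i_j!}\Big(\frac{\partial}{\partial X_j}\Big)^{i_j}.$$
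The index $\operatorname{Ind}(F,\mathbf x)$ of a non-zero polynomial $F$ at $\mathbf x\in\mathbf C^m$ is the least $(\mathbf i/\mathbf r)$ for which $\partial_{\mathbf i}F(\mathbf x)\ne0$.

**Proposition 3.1.** *Let $0<\theta\le1$, and let $r_1,\dots,r_m$ be positive integers with sum $D$ such that*
$$r_j/r_{j+1}>\mathrm e/\theta\qquad(1\le j<m),\tag{3.1}$$
*where $\mathrm e=2.718\ldots$ Let $F\in\mathbf Z[X_1,\dots,X_m]$ be non-zero and of degree at most $r_j$ in $X_j$ for each $j$. Let $\boldsymbol\beta\in\mathbf Q^m$ satisfy*
$$r_jh(\beta_j)>(\mathrm e/\theta)^m\big(\log L(F)+(m+1)D\big)\qquad(1\le j\le m).\tag{3.2}$$
*Then $\operatorname{Ind}(F,\boldsymbol\beta)<m\theta$.*

Evertse's version [7], quoted as Lemma A.7 in [3], has $2m^2/\theta$ in place of $\mathrm e/\theta$ in (3.1), and $(3m^2/\theta)^m$ in place of $(\mathrm e/\theta)^m$ in its height condition. Both improvements are needed for the right-hand side of (2.4) to be linear in $K$.

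Like the proof in [7], ours follows the lines of Faltings' Product Theorem [9]. We use intersection multiplicities, as does Rémond [15] following Philippon. The dependence of the ratio on $m$ is removed by keeping track of all the levels at which the codimension of the zero locus jumps. This idea is taken from Demailly's self-intersection inequality [6].

## 4. A lemma on repetitions

As in Schmidt's proof of the Subspace Theorem [16], we look for a hyperplane spanned by small integer points.

**Lemma 4.1.** *Let $n\ge1$. There exist $k\in\{1,2\}$, integers $t_1,\dots,t_k$ in $[0,R(n,\xi,b)]$, linearly independent points $\mathbf v_0,\dots,\mathbf v_k\in\mathbf Z^{k+1}$ and a rational number $\beta$ with the following properties.*

*(i) For the norm on $\mathbf C^{k+1}$ given by*
$$\|\mathbf Y\|=\max\Big(|Y_0|,\ b^n\max_{1\le i\le k}|Y_i-b^{t_i}\xi Y_0|\Big),$$
*we have $\|\mathbf v_0\|=b^n$ and $\|\mathbf v_i\|\le2b^{(\frac k{k+1}-\frac1{12})n}$ for $1\le i\le k$.*

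*(ii) $|\xi-\beta|\le b^{-n/2}$.*

*(iii) If $\Lambda$ is a non-zero linear form vanishing at $\mathbf v_1,\dots,\mathbf v_k$, then $\Lambda(1,b^{t_1}X,\dots,b^{t_k}X)$ is a non-zero constant multiple of $X-\beta$.*

*Proof.* Let $t=R(n,\xi,b)$ and let $s$ be as in (2.2). Write $b^t\xi=P+y$ and $b^s\xi=P'+y'$, with $P,P'\in\mathbf Z$ and $y,y'\in[0,1)$. Then $|y-y'|\le b^{-n}$.

Let $\lambda_1\le\lambda_2$ be the successive minima of $\mathbf Z^2$ for the norm
$$(q,p)\mapsto\max(|q|,\,b^n|p-qy|),$$
attained at independent points $(q_1,p_1)$ and $(q_2,p_2)$. The unit ball has area $4b^{-n}$, so Minkowski's second theorem gives $\lambda_1\lambda_2\le b^n$.

Suppose first that $\lambda_1\le b^{5n/12}$. Then $q_1\ne0$. We take $k=1$, $t_1=t$ and
$$\mathbf v_0=(0,1),\qquad \mathbf v_1=(q_1,\,q_1P+p_1),\qquad\beta=\frac{q_1P+p_1}{q_1b^t}.$$
Then $\|\mathbf v_1\|=\lambda_1$ and $|\xi-\beta|\le|p_1-q_1y|\le b^{-7n/12}$. The form $\Lambda$ is proportional to $q_1Y_1-(q_1P+p_1)Y_0$, which gives (iii).

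Otherwise $\lambda_2\le b^{7n/12}$. We take $k=2$, $t_1=t$, $t_2=s$ and
$$\mathbf v_0=(0,1,0),\qquad\mathbf v_i=(q_i,\,q_iP+p_i,\,q_iP'+p_i)\quad(i=1,2),\qquad\beta=\frac{P-P'}{b^t-b^s}.$$
Since $b^n|p_i-q_iy'|\le b^n|p_i-q_iy|+|q_i|$, we have $\|\mathbf v_i\|\le2\lambda_i\le2b^{7n/12}$. Also $|\xi-\beta|\le|y-y'|\le b^{-n}$. The form $\Lambda$ is proportional to $Y_1-Y_2-(P-P')Y_0$. This gives (iii), and shows that $\mathbf v_0$ is independent of $\mathbf v_1,\mathbf v_2$. ∎

## 5. The auxiliary polynomial

Let $K\ge1$ and $Q>0$ be real numbers, and let $m$ be an integer with
$$m\ge57000\,K\log(4d).\tag{5.1}$$
For $1\le j\le m$, let $k_j\in\{1,2\}$, let $r_j$ be a positive integer, and let $t_{ji}$ $(1\le i\le k_j)$ be non-negative integers with
$$r_jt_{ji}\le KQ.\tag{5.2}$$
Put
$$D=\sum_{j=1}^m r_j,\qquad \kappa=\sum_{j=1}^m\frac{k_j}{k_j+1}.$$

We work with variables $X_{ji}$ $(1\le j\le m,\ 1\le i\le k_j)$. Let $\mathcal E$ be the set of tuples $\mathbf e=(e_{ji})$ of non-negative integers such that $|\mathbf e_j|:=\sum_ie_{ji}\le r_j$ for every $j$. For $\mathbf e\in\mathcal E$ we put
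$$w(\mathbf e)=\sum_{j,i}t_{ji}e_{ji},\qquad \sigma(\mathbf e)=\sum_{j}\frac{|\mathbf e_j|}{r_j}.$$

Restricting the monomials in order to save on denominators is a classical device; compare Schneider [17]. We cut at a level of $w$ at which the number of monomials falls off quickly. This level may lie far below the mean of $w$, so no concentration estimate for $w$ is needed. That is why (5.1) is linear in $K$.

**Lemma 5.1.** *There exist an integer $a\ge0$ and a non-zero polynomial $F$ with integer coefficients such that:*

*(i) every monomial $\mathbf X^{\mathbf e}$ of $F$ has $\mathbf e\in\mathcal E$ and $w(\mathbf e)\le a$;*

*(ii) $L(F)\le(36H)^D$;*

*(iii) in the expansion $F=\sum_{\mathbf e\in\mathcal E}c_{\mathbf e}\prod_{j,i}(X_{ji}-\xi)^{e_{ji}}$, we have $c_{\mathbf e}=0$ unless*
$$w(\mathbf e)>a-\frac{mQ}{48}\quad\text{and}\quad\sigma(\mathbf e)>\kappa-\frac m{48}.\tag{5.3}$$

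*Proof.* For $\nu\ge0$, let $N_\nu$ be the number of $\mathbf e\in\mathcal E$ with $w(\mathbf e)\le(K-\nu/48)mQ$. By (5.2) we have $N_0=\operatorname{Card}\mathcal E$, while $N_\nu=0$ for $\nu>48K$. Let $\nu$ be the least non-negative integer with $N_{\nu+1}\le N_\nu/(4d)$. Then $\nu\le48K$, and $N:=N_\nu$ satisfies
$$N\ge(4d)^{-48K}\operatorname{Card}\mathcal E.\tag{5.4}$$
Let $a$ be the integer part of $(K-\nu/48)mQ$. Exactly $N$ monomials are allowed by (i). At most $N_{\nu+1}\le N/(4d)$ elements of $\mathcal E$ violate the first inequality of (5.3).

Now choose $\mathbf e$ uniformly at random in $\mathcal E$. The variables $|\mathbf e_j|/r_j$ are independent and take values in $[0,1]$. Their means are $k_j/(k_j+1)$, because $r_j-|\mathbf e_j|,e_{j1},\dots,e_{jk_j}$ are identically distributed with sum $r_j$. Hoeffding's inequality [13] states that a sum of $m$ independent variables with values in $[0,1]$ falls short of its mean by $\tau m$ or more with probability at most $\exp(-2\tau^2m)$. Hence, by (5.1) and (5.4), the number of elements of $\mathcal E$ violating the second inequality of (5.3) is at most
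$$\exp(-m/1152)\operatorname{Card}\mathcal E\le(4d)^{-49K}\operatorname{Card}\mathcal E\le N/(4d).$$
So (iii) requires the vanishing of at most $N/(2d)$ of the $c_{\mathbf e}$.

Each $c_{\mathbf e}$ is a linear form in the $N$ coefficients of $F$. Its coefficients are of the shape $B\xi^l$, with integers $0\le B\le2^D$ and $0\le l\le D$. Let $A$ be the leading coefficient of the minimal polynomial of $\xi$. By induction on $l$, the number $(A\xi)^l$ is a linear combination of $1,\xi,\dots,\xi^{d-1}$ with integer coefficients of absolute value at most $(2H)^l$. Therefore $A^Dc_{\mathbf e}=0$ amounts to $d$ linear equations with integer coefficients of absolute value at most $(4H)^D$.

We have at most $N/2$ equations in $N$ unknowns. Siegel's Lemma gives a non-zero integer solution with entries of absolute value at most $N(4H)^D$. Since $N\le\operatorname{Card}\mathcal E\le3^D$, we obtain (ii). ∎

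## 6. Completion of the proofs of Theorems 2.1 and 2.2

**Proposition 6.1.** *Let $K\ge1$ and let $m$ be an integer satisfying (5.1). There are no integers $n_1,\dots,n_m$ such that*
$$n_1\ge2^{8m}\log(3H),\qquad n_{j+1}>2^8n_j\quad(1\le j<m),\tag{6.1}$$
*and $R(n_j,\xi,b)\le Kn_j$ for every $j$.*

*Proof.* Suppose that such integers exist. Put $Q=n_1\cdots n_m$ and $r_j=Q/n_j$. Then
$$D=r_1+\dots+r_m\le\frac{2Q}{n_1}\le\frac{2^{1-8m}Q}{\log(3H)}.\tag{6.2}$$
Lemma 4.1, applied to $n_j$, provides $k_j$, integers $t_{ji}$, a norm $\|\cdot\|_j$, points $\mathbf v_{j0},\dots,\mathbf v_{jk_j}$ and a rational number $\beta_j$. Condition (5.2) holds because $t_{ji}\le Kn_j$. Let $a$ and $F$ be given by Lemma 5.1.

*Step 1. Vanishing along hyperplanes.* Introduce blocks of variables $\mathbf Y_j=(Y_{j0},\dots,Y_{jk_j})$ and put
$$G(\mathbf Y_1,\dots,\mathbf Y_m)=b^a\prod_{j=1}^mY_{j0}^{r_j}\cdot F\bigg(\Big(\frac{Y_{ji}}{b^{t_{ji}}Y_{j0}}\Big)_{j,i}\bigg).$$
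By Lemma 5.1 (i), this is a polynomial with integer coefficients, homogeneous of degree $r_j$ in $\mathbf Y_j$. We have
$$G=\sum_{\mathbf e}c_{\mathbf e}\,b^{a-w(\mathbf e)}\prod_{j=1}^m\Big(Y_{j0}^{r_j-|\mathbf e_j|}\prod_{i=1}^{k_j}(Y_{ji}-b^{t_{ji}}\xi Y_{j0})^{e_{ji}}\Big).$$
Since $0<\xi<1$, we have $\sum|c_{\mathbf e}|\le2^DL(F)\le(72H)^D$. Also $\sum_jn_j|\mathbf e_j|=Q\sigma(\mathbf e)$. Hence (5.3) gives, for all complex values of the variables,
$$|G(\mathbf Y_1,\dots,\mathbf Y_m)|\le(72H)^D\,b^{Q(m/24-\kappa)}\prod_{j=1}^m\|\mathbf Y_j\|_j^{r_j}.\tag{6.3}$$

Make the invertible substitution $\mathbf Y_j=\sum_{i=0}^{k_j}T_{ji}\mathbf v_{ji}$. It turns $G$ into a polynomial $\sum g_{\mathbf f}\mathbf T^{\mathbf f}$ with integer coefficients, in which $\sum_if_{ji}=r_j$ for each $j$. On the torus $|T_{ji}|=\|\mathbf v_{ji}\|_j^{-1}$ we have $\|\mathbf Y_j\|_j\le3$. By Lemma 4.1 (i),
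$$\prod_{j,i}\|\mathbf v_{ji}\|_j^{f_{ji}}\le2^D\,b^{Q(\kappa-m/12+\sum_jf_{j0}/r_j)}.$$
Cauchy's inequality and (6.3) now give
$$|g_{\mathbf f}|\le(432H)^D\,b^{Q(\sum_jf_{j0}/r_j-m/24)}.$$
By (6.2) we have $(432H)^D\le2^Q\le b^{Qm/48}$. As $g_{\mathbf f}$ is an integer, it vanishes unless $\sum_jf_{j0}/r_j\ge m/48$.

The coordinate $T_{j0}$ is a non-zero linear form $\Lambda_j(\mathbf Y_j)$ vanishing at $\mathbf v_{j1},\dots,\mathbf v_{jk_j}$. Put
$$\ell_j=\Lambda_j(1,b^{t_{j1}}X_{j1},\dots,b^{t_{jk_j}}X_{jk_j}).$$
Setting $Y_{j0}=1$ and $Y_{ji}=b^{t_{ji}}X_{ji}$, we see that $F$ lies in the ideal of $\mathbf Q[\mathbf X]$ generated by the products
$$\ell_1^{f_1}\cdots\ell_m^{f_m}\quad\text{with}\quad\sum_jf_j/r_j\ge m/48.\tag{6.4}$$

*Step 2. Reduction to one variable in each block.* Write $X_{j1}=X_j$ and, if $k_j=2$, write $X_{j2}=X_j+W_j$. By Lemma 4.1 (iii),
$$\ell_j=u_j(X_j-\beta_j)+u_j'W_j\qquad\text{with }u_j\ne0,$$
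the last term being absent if $k_j=1$. So the $\ell_j$ and the $W_j$ form a system of affine coordinates. We may therefore write
$$F=\sum_{\mathbf g}\mathbf W^{\mathbf g}F_{\mathbf g}(\ell_1,\dots,\ell_m),$$
where every $F_{\mathbf g}$ contains only monomials as in (6.4).

Choose $\mathbf g$ minimal for the componentwise order such that $F_{\mathbf g}\ne0$. Regard $F$ as a polynomial in the $W_j$ over $\mathbf Z[X_1,\dots,X_m]$, and let $F^*$ be the coefficient of $\mathbf W^{\mathbf g}$. By the minimality of $\mathbf g$,
$$F^*=F_{\mathbf g}\big(u_1(X_1-\beta_1),\dots,u_m(X_m-\beta_m)\big).$$
Thus $F^*$ is a non-zero polynomial with integer coefficients, of degree at most $r_j$ in $X_j$, and
$$L(F^*)\le2^DL(F)\le(72H)^D,\qquad\operatorname{Ind}(F^*,\boldsymbol\beta)\ge m/48.\tag{6.5}$$

*Step 3. Application of Roth's Lemma.* Take $\theta=1/48$, so that $\mathrm e/\theta<131$. Then (3.1) follows from (6.1).

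Let $\phi$ be the minimal polynomial of $\xi$. It has no rational root, and $|\phi'|\le4^dH$ on $[-2,2]$. By Lemma 4.1 (ii),
$$\exp(-d\,h(\beta_j))\le|\phi(\beta_j)|\le4^dH\,2^{-n_j/2}.$$
By (5.1) we have $4d\le\exp(m/57000)$ and $m>10^5$. With (6.1), this gives $\log(4^dH)\le2d\log(3H)\le n_j/11$. It follows that $h(\beta_j)\ge n_j/(4d)$, that is,
$$r_jh(\beta_j)\ge Q/(4d).$$
On the other hand, (6.2) and (6.5) give
$$(\mathrm e/\theta)^m\big(\log L(F^*)+(m+1)D\big)\le131^m(m+5)D\log(3H)\le2(m+5)\Big(\frac{131}{256}\Big)^mQ<\frac Q{4d}.$$
So (3.2) holds. Proposition 3.1 yields $\operatorname{Ind}(F^*,\boldsymbol\beta)<m/48$, which contradicts (6.5). ∎

*Proof of Theorem 2.2.* Let $m$ be the least integer satisfying (5.1), and put $n_0=2^{8m}\log(3H)$. The integers $n<n_0$ contribute at most $1+\log n_0$ to the sum in (2.4).

The integers $n\ge n_0$ with $R(n,\xi,b)\le Kn$ meet fewer than $9m$ of the intervals $[2^l,2^{l+1})$. Otherwise, picking one of them in every ninth interval that they meet, we would contradict Proposition 6.1. Each such interval contributes at most $1$. Hence the sum is at most
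$$1+8m\log2+\log\log(3H)+9m\le15m+\log\log(3H).$$
Finally, $15m\le15\cdot57001\,K\log(4d)\le10^6K\log(4d)$. ∎

*Proof of Theorem 2.1.* Let $N$ be so large that $K=\delta\log N$ is at least $1$. If $n\le N$ and $p(n,\xi,b)\le\delta n\log n$, then $R(n,\xi,b)\le Kn$ by (2.3). By Theorem 2.2, the sum of the reciprocals of these $n$ is at most
$$10^6\delta\log(4d)\log N+\log\log(3H).$$
This proves the bound for the density. If $\delta<10^{-6}/\log(4d)$, that bound is less than $1$, so $p(n,\xi,b)>\delta n\log n$ for infinitely many $n$. This gives (1.2). ∎

## 7. Final remarks

The dependence on $H$ in (2.4) is best possible. The number $\xi=b^{-l}/\sqrt2$ has $d=2$ and $H=2b^{2l}$, and $R(n,\xi,b)=1$ for $n<l$. For $K=1$ the sum in (2.4) is therefore at least $\log l=\log\log(3H)-O_b(1)$.

We have not proved that (1.1) holds for $\eta=1$, nor that $p(n,\xi,b)\gg n\log n$ for every large $n$. In Proposition 6.1, both the number of lengths and the logarithm of the threshold in (6.1) are of order $K$. To make the upper limit in (1.2) infinite by the argument of Section 6, one would have to reduce both to $o(K)$.

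## Appendix. Proof of Proposition 3.1

Let $g_1,\dots,g_c$ be polynomials with an isolated common zero $\mathbf x\in\mathbf C^c$. The multiplicity of this zero is the dimension of the quotient of the local ring at $\mathbf x$ by $(g_1,\dots,g_c)$. We use two standard facts.

* The multiplicity is at least the product of the orders of vanishing of the $g_k$ at $\mathbf x$ [11, Corollary 12.4].
* After a sufficiently small perturbation of the $g_k$, the multiplicities of the zeros near $\mathbf x$ add up to the original multiplicity [12, Chapter 5, §2].

We also use the Mahler measure $M$ of polynomials in several variables. It is multiplicative. By Jensen's formula, it does not increase when a polynomial is replaced by its leading coefficient in one of the variables. In particular, $M\ge1$ on non-zero polynomials with integer coefficients.

Let $Z\subset\mathbf C^m$ be an irreducible variety of codimension $c\ge1$. Call a set $A\subset\{1,\dots,m\}$ *normal* to $Z$ if it has $c$ elements and the coordinates $X_j$, $j\notin A$, are algebraically independent on $Z$. Put $r_A=\prod_{j\in A}r_j$.

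**Lemma A.1.** *Let $G_1,\dots,G_c\in\mathbf Z[X_1,\dots,X_m]$ have degree at most $r_j$ in $X_j$ for each $j$, and length at most $L$. Let $Z$ be an irreducible component of codimension $c$ of their zero set in $\mathbf C^m$. Suppose that*
$$\operatorname{Ind}(G_k,\mathbf x)\ge(c+1-k)\theta\qquad(\mathbf x\in Z,\ 1\le k\le c).\tag{A.1}$$

*(i) If $A$ and $B$ are normal to $Z$, then $r_B\le(\mathrm e/\theta)^cr_A$.*

*(ii) If a coordinate $X_l$ takes a constant rational value $\beta_l$ on $Z$, then $r_lh(\beta_l)\le(\mathrm e/\theta)^c\log L$.*

*Proof.* Let $Z^\circ$ be the set of smooth points of $Z$ that lie on no other component, and at which the projection $\mathbf x\mapsto(x_j)_{j\notin A}$ from $Z$ is a local isomorphism for every normal set $A$. It is open and dense in $Z$.

Let $\mathbf x\in Z^\circ$ and let $A$ be normal. The restrictions of the $G_k$ to the slice $\{X_j=x_j:j\notin A\}$ have an isolated zero at $\mathbf x$. Its multiplicity $\mu$ depends neither on $\mathbf x$ nor on $A$. Indeed, near $\mathbf x$ the scheme defined by the $G_k$ is a complete intersection, hence Cohen–Macaulay, and the slice is transversal to its support $Z$. So $\mu$ is the length of this scheme at the generic point of $Z$ [14, Theorems 14.7 and 17.11].

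*A lower bound for $\mu$.* Use the slice given by a normal set $B$. Let $N=r_1\cdots r_m$, and substitute $X_j=x_j+Y_j^{N/r_j}$ for $j\in B$. This multiplies the multiplicity by $N^c/r_B$. By (A.1), the $k$-th polynomial now vanishes at the origin to order at least $N(c+1-k)\theta$. Hence
$$\mu\ge c!\,\theta^c\,r_B.\tag{A.2}$$

*Upper bounds for $\mu$.* We use a perturbation in the manner of Canny [5]. Let $A=\{j_1,\dots,j_c\}$ be normal, write $\mathbf X'=(X_j)_{j\notin A}$, and put
$$E_k=X_{j_k}^{(c+1)r_{j_k}}-U\,G_k\quad(1\le k\le c),\qquad\Delta=(c+1)^cr_A,$$
where $U$ is a new variable. Give $X_j$ the weight $1/r_j$ for $j\in A$, and treat $U$ and $\mathbf X'$ as coefficients. The first term of $E_k$ has weight $c+1$, and all its other terms have weight at most $c$. So, modulo the $E_k$, every monomial reduces to a $\mathbf Z[U,\mathbf X']$-linear combination of the $\Delta$ monomials
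$$\prod_{j\in A}X_j^{i_j},\qquad 0\le i_j<(c+1)r_j.\tag{A.3}$$

For any complex values $(u,\mathbf x')$ of $(U,\mathbf X')$, the leading monomials of the $E_k$ are pairwise coprime. Hence the $E_k$ form a Gröbner basis, and (A.3) is a basis of the quotient algebra. The specialized system thus has exactly $\Delta$ zeros $\mathbf y=(y_j)_{j\in A}$, counted with multiplicity.

Take $\mathbf x\in Z^\circ$, put $\mathbf x'=(x_j)_{j\notin A}$, and let $u\to\infty$. Since $-E_k/u$ tends to $G_k$, exactly $\mu$ of these zeros tend to $(x_j)_{j\in A}$. Hence $\mu\le\Delta$. Together with (A.2) and
$$\frac{(c+1)^c}{c!}=\prod_{k=1}^c\Big(1+\frac1k\Big)^k\le\mathrm e^c,\tag{A.4}$$
this proves (i).

Now suppose that $X_l=\beta_l$ on $Z$, and write $\beta_l=p/q$ in lowest terms. Then $l\in A$. Reducing the products of $X_l$ with the monomials (A.3) gives a matrix over $\mathbf Z[U,\mathbf X']$. Under every specialization, it becomes the matrix of multiplication by $X_l$. Its characteristic polynomial $\chi\in\mathbf Z[U,\mathbf X',T]$ therefore satisfies
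$$\chi(u,\mathbf x',T)=\prod_{\mathbf y}(T-y_l),$$
the product being over the $\Delta$ zeros.

Suppose that $u$ and all coordinates of $\mathbf x'$ have modulus $1$. For a zero $\mathbf y$, put $\rho=\max_{j\in A}|y_j|^{r_j}$. If $\rho>1$, the equation $E_k=0$ for an index $j_k$ attaining the maximum gives $\rho^{c+1}\le L\rho^c$. So $\rho\le L$ in all cases, and Jensen's formula gives
$$M(\chi)\le L^{\Delta/r_l}.$$

Let $\chi_0(\mathbf X',T)U^\nu$ be the leading term of $\chi$ with respect to $U$. Take again $\mathbf x\in Z^\circ$ and let $u\to\infty$. The polynomials $u^{-\nu}\chi(u,\mathbf x',T)$ tend to $\chi_0(\mathbf x',T)$, and at least $\mu$ of their roots tend to $\beta_l$. Hence $(T-\beta_l)^\mu$ divides $\chi_0(\mathbf x',T)$. The points $\mathbf x'$ obtained in this way are Zariski dense in $\mathbf C^{m-c}$. By Gauss's Lemma, $(qT-p)^\mu$ divides $\chi_0$ in $\mathbf Z[\mathbf X',T]$. Therefore
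$$\mu\,h(\beta_l)\le\log M(\chi_0)\le\log M(\chi)\le\frac{\Delta}{r_l}\log L.$$
Using (A.2) with $B=A$, and (A.4), we obtain (ii). ∎

**Lemma A.2.** *Assume (3.1). Let $Z\subset\mathbf C^m$ be an irreducible variety of codimension $c\ge1$ on which no coordinate is constant. Then there are sets $A$ and $B$ normal to $Z$ with $r_B>(\mathrm e/\theta)^cr_A$.*

*Proof.* We work in the function field of $Z$. Let $A$ be the set of $j$ such that $X_j$ is algebraic over $\mathbf C(X_1,\dots,X_{j-1})$. Let $B$ be the set of $j$ such that $X_j$ is algebraic over $\mathbf C(X_{j+1},\dots,X_m)$. Both sets are normal to $Z$.

For $1\le l<m$, let $\tau_l$ and $\tau_l'$ be the transcendence degrees over $\mathbf C$ of $\mathbf C(X_1,\dots,X_l)$ and $\mathbf C(X_{l+1},\dots,X_m)$, respectively. Then
$$\gamma_l:=\operatorname{Card}\{j\in A:j>l\}-\operatorname{Card}\{j\in B:j>l\}=\tau_l+\tau'_l-(m-c)\ge0.$$
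Suppose that $l+1\in A$. Being non-constant, $X_{l+1}$ belongs to a transcendence basis of the second field, and it is algebraic over the first. So $m-c\le\tau_l+\tau_l'-1$, that is, $\gamma_l\ge1$. Since $1\notin A$, we get $\sum_l\gamma_l\ge c$. By (3.1),
$$\frac{r_B}{r_A}=\prod_{l=1}^{m-1}\Big(\frac{r_l}{r_{l+1}}\Big)^{\gamma_l}>(\mathrm e/\theta)^c.\qquad∎$$

*Proof of Proposition 3.1.* Suppose that $\operatorname{Ind}(F,\boldsymbol\beta)\ge m\theta$. For $s\ge0$, put
$$Z_s=\{\mathbf x\in\mathbf C^m:\operatorname{Ind}(F,\mathbf x)>s\}.$$
This is the zero set of the $\partial_{\mathbf i}F$ with $(\mathbf i/\mathbf r)\le s$. For $1\le k\le m+1$, let $s_k$ be the least $s\ge0$ such that $Z_s$ has no irreducible component through $\boldsymbol\beta$ of codimension less than $k$. It exists because the index takes only finitely many values. We have
$$0=s_1\le s_2\le\dots\le s_{m+1}=\operatorname{Ind}(F,\boldsymbol\beta).$$

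Choose $c\in\{1,\dots,m\}$ for which $s_{c+1}-c\theta$ is maximal. The maximum is at least $s_{m+1}-m\theta\ge0=s_1$. Hence
$$s_{c+1}-s_k\ge(c+1-k)\theta\qquad(1\le k\le c).\tag{A.5}$$
In particular $s_c<s_{c+1}$. Take $s\in[s_c,s_{c+1})$ so close to $s_{c+1}$ that the index takes no value in $(s,s_{c+1})$. Then $Z_s$ has a component $Z$ through $\boldsymbol\beta$ of codimension exactly $c$, and
$$\operatorname{Ind}(F,\mathbf x)\ge s_{c+1}\qquad(\mathbf x\in Z).\tag{A.6}$$

We construct $G_1,\dots,G_c$ by induction, with two properties:

* $G_k$ is a linear combination of the $\partial_{\mathbf i}F$ with $(\mathbf i/\mathbf r)\le s_k$, with coefficients in $\{0,1,\dots,D^m\}$;
* every component through $\boldsymbol\beta$ of the zero set of $G_1,\dots,G_k$ has codimension $k$.

Suppose that $G_1,\dots,G_{k-1}$ have been found. By Bézout's inequality, their zero set has at most $D^m$ components through $\boldsymbol\beta$. (For $k=1$, the only one is $\mathbf C^m$.) Each of them has codimension $k-1$, so it is not contained in $Z_{s_k}$. The coefficient vectors whose combination vanishes identically on a given component therefore lie in a hyperplane. A union of at most $D^m$ hyperplanes cannot contain all vectors with entries in $\{0,\dots,D^m\}$. So we may choose $G_k$ vanishing identically on none of these components, which completes the induction.

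The $G_k$ have integer coefficients and degree at most $r_j$ in $X_j$. Since $\sum_{\mathbf i}L(\partial_{\mathbf i}F)\le2^DL(F)$, their lengths are at most $L:=D^m2^DL(F)$, and
$$\log L\le\log L(F)+(m+1)D.$$
By (A.5) and (A.6), they satisfy (A.1). In particular they vanish on $Z$. As $Z$ passes through $\boldsymbol\beta$ and has codimension $c$, it is a component of their zero set. Thus Lemma A.1 applies.

By Lemma A.1 (i) and Lemma A.2, some coordinate $X_l$ is constant on $Z$. Its value is $\beta_l$, so Lemma A.1 (ii) gives
$$r_lh(\beta_l)\le(\mathrm e/\theta)^m\big(\log L(F)+(m+1)D\big).$$
This contradicts (3.2). ∎
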